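\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remarks}[theorem]{Remarks}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{\theenumi)}
\newcommand{\R}{\mathbb R}
\newcommand{\bW}{\mathbb W}
\newcommand{\dd}{{\rm d}}
\newcommand{\ee}{{\rm e}}
\newcommand{\ii}{{\rm i}}
\newcommand{\dk}{\bar{\rm d}k}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
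\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\sA}{\mathsf A}
\newcommand{\sE}{\mathsf E}
\newcommand{\sH}{\mathsf H}
\newcommand{\sR}{\mathsf R}
\newcommand{\sW}{\mathsf W}
\newcommand{\sm}{\mathsf m}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fo}{\mathfrak o}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fe}{\mathfrak e}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title{Kinetic theory and sound waves for a dilute two-dimensional Fermi gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the real-time dynamics of a dilute two-dimensional Fermi gas with a repulsive interaction of finite range, hard discs included, at any fixed ratio of the temperature to the Fermi temperature. Let $\delta=|\ln\varrho a^2|^{-1}$, with $\varrho$ the density and $a$ the scattering length, and let the size of the system be a large power of $\delta^{-1}$. We prove that equilibrium time correlations on the scale $\delta^{-2}$ obey the linearized Uehling--Uhlenbeck equation with the universal scattering amplitude $8\pi\delta$. We also derive the propagation of sound, at wavelengths and times that exceed the kinetic scale by an arbitrary power of $\delta^{-1}$. No noise, ultraviolet cutoff or ergodic hypothesis is used.
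\end{abstract}

\tableofcontents

\section{Introduction and main result}

We consider fermions of spin $\frac12$ on the torus $\Lambda=(\R/L\mathbb Z)^2$, with dual lattice $\Lambda^*$. The Hamiltonian for $N$ particles acts on $\bigwedge^NL^2(\Lambda,\mathbb C^2)$ as
\begin{equation}
H_N=-\sum_{i=1}^N\Delta_{x_i}+\sum_{i<j}V(x_i-x_j),
\end{equation}
where $V$ is the periodization of $a^{-2}V_\infty(x/a)$. On Fock space we put $H=\bigoplus_N(H_N-\mu N)$.

\begin{assumption}\label{ass}
$V_\infty:\R^2\to[0,\infty]$ is measurable, radial and compactly supported, and has scattering length $1$.
\end{assumption}

Hard discs of diameter $a$ are allowed. We fix $\beta>0$ and $\mu\in\R$ and let $a\to0$. By scaling, this is the low density limit for a fixed potential, at an arbitrary fixed degree of degeneracy. With $\dk=(2\pi)^{-2}\dd k$, let
\[
\eps(k)=|k|^2-\mu,\quad n(k)=\frac1{1+\ee^{\beta\eps(k)}},\quad \varrho=2\!\int\! n\,\dk,\quad \fe=2\!\int\!|k|^2n\,\dk,\quad \delta=\frac1{|\ln\varrho a^2|}.
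\]
Our object is the time correlation function
\begin{equation}
\cC(A,B;t)=Z^{-1}\Tr\big[\ee^{-(\beta/2+\ii t)H}A^*\ee^{-(\beta/2-\ii t)H}B\big],\qquad Z=\Tr\ee^{-\beta H}.
\end{equation}
With $\rho=Z^{-1}\ee^{-\beta H}$, it is the linear response of $B$ at time $t$ to the perturbation $\rho^{1/2}A^*\rho^{1/2}$ of the initial state. It is well defined for hard discs, where $\ee^{-zH}=0$ on forbidden configurations.

A \emph{test function} $\phi(k,s)$, with spin $s=\pm$, is the sum of a function of $s$ alone and a smooth function of compact support. For $0\ne q\in\Lambda^*$ we consider the Fourier modes of the Wigner function,
\[
N_q(\phi)=L^{-1}\sum_{k,s}\phi(k,s)\,a^*_{k+q,s}a_{k,s}.
\]

Let $\cH$ be the Hilbert space with inner product $\jb{\zeta,\phi}=\sum_s\int\bar\zeta\phi\,n(1-n)\,\dk$. Given $k_1,k_2,k_3$, put $k_4=k_1+k_2-k_3$, $E=|k_1|^2+|k_2|^2-|k_3|^2-|k_4|^2$ and $n_i=n(k_i)$. With $\delta_0$ the Dirac measure, define
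\begin{gather}
\dd\nu_{k_1}=(8\pi)^2\,2\pi\delta_0(E)\,\frac{n_2(1-n_3)(1-n_4)}{1-n_1}\,\dk_2\,\dk_3,\qquad \nu(k)=\int\dd\nu_k,\nonumber\\
(\cL\phi)(k_1,s)=\int\big[\phi(k_1,s)+\phi(k_2,-s)-\phi(k_3,s)-\phi(k_4,-s)\big]\,\dd\nu_{k_1}.\label{defL}
\end{gather}
This is the linearized Uehling--Uhlenbeck operator \cite{UU} for $s$-wave scattering. It is bounded and non-negative on $\cH$. Its kernel is spanned by $1$, $s$, the two components of $k$, and $|k|^2$ (see Section \ref{sec:concl}). Let $\Pi$ be the orthogonal projection onto this kernel.

\begin{theorem}\label{main}
Let $V_\infty$ satisfy Assumption \ref{ass}. Fix $\gamma_L\ge10$, $T>0$ and test functions $\phi,\zeta$. Let $a\to0$, with $\delta^{-10}\le L\le\delta^{-\gamma_L}$ and $k,q\in\Lambda^*$, $q\neq0$. The following hold uniformly in $\tau\in[0,T]$.
\begin{enumerate}
\item[(a)] \emph{Kinetic equation.} If $q/\delta^2\to Q\in\R^2$, then
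\[
\cC\big(N_q(\zeta),N_q(\phi);\tau/\delta^2\big)\to\big\langle\zeta,\ee^{\tau(2\ii Q\cdot k-\cL)}\phi\big\rangle .
\]
\item[(b)] \emph{Quasi-particle lifetime.} If $k\to k_0$, then
\[
\big|\cC(a^*_{k,s},a^*_{k,s};\tau/\delta^2)\big|\to\sqrt{n(k_0)(1-n(k_0))}\;\ee^{-\tau\nu(k_0)/2}.
\]
\item[(c)] \emph{Sound.} If $q/\delta^2\to0$ and $q/|q|\to\hat q$, then, with $\cA=\Pi(2\hat q\cdot k)\Pi$,
\[
\big|\cC\big(N_q(\zeta),N_q(\phi);\tau/|q|\big)-\jb{\Pi\zeta,\ee^{\ii\tau\cA}\Pi\phi}\big|\le\|(1-\Pi)\zeta\|\,\|(1-\Pi)\phi\|+o(1).
\]
In particular, the particle density satisfies
\begin{equation}\label{sound}
\cC\big(N_q(1),N_q(1);\tau/|q|\big)\to2\!\int\! n(1-n)\,\dk-\frac{\varrho^2}{2\beta\fe}\,(1-\cos c\tau),\qquad c^2=\frac{4\fe}\varrho .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remarks}
\begin{enumerate}
\item The first correction to the ground state energy, $8\pi\delta\varrho_\uparrow\varrho_\downarrow$, was derived in \cite{LSS}. Hainzl, Saxler and Seiringer \cite{HSS} obtained the next term as an upper bound. It is the analogue of the Huang--Yang term, which in three dimensions was established in \cite{GHNS}, and it is an integral of Pauli factors against $(8\pi\delta)^2/E$. Theorem \ref{main} shows that the same factors, integrated against $(8\pi\delta)^2\delta_0(E)$, govern the relaxation of the gas. Again the potential enters only through $a$.

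\item Deriving the quantum Boltzmann equation from the Schr\"odinger equation is an old problem. For weak coupling there are conditional and term-by-term results \cite{ESY,BCEP,LS1}. Lukkarinen and Spohn \cite{LS2} proved the kinetic damping of the equilibrium two-point function for a weakly nonlinear lattice Schr\"odinger equation. Madsen, Nam, Spohn and Tran \cite{MNST} proved such a damping for weakly coupled lattice fermions; this is the closest precedent of (b). For classical hard spheres, the analogue of (a) is due to Bodineau, Gallagher, Saint-Raymond and Simonella \cite{BGSS}. Here the interaction is not weak, and the gas is degenerate.

\item Nachtergaele and Yau \cite{NY} derived the Euler equations for fermions under an unproved ergodic hypothesis, together with technical assumptions. Part (c) gives the linearized Euler equations of the dilute gas without such hypotheses. Since $\gamma_L$ is arbitrary, the number of collisions per particle in the time $\tau/|q|$ can be any power of $\delta^{-1}$. The speed $c$ is the adiabatic speed of sound.

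\item The theorem concerns linear response around equilibrium. The limits $L\to\infty$ and $a\to0$ are taken jointly, and we do not treat the case where $L\to\infty$ first. We do not reach the time scale of viscous damping, nor do we address the lower bound left open in \cite{HSS}.
\end{enumerate}
\end{remarks}

\subsection{Strategy of the proof}

The proof first replaces $H$ by a weakly coupled Hamiltonian with the same time correlations, and then analyzes that Hamiltonian.

Section \ref{sec:soft} starts from the observation, used for trial states in \cite{FGJMO,HSS}, that a Jastrow factor trades $V$ for a ring potential of strength about $8\pi\delta$. We upgrade this to a comparison of resolvents, with an error smaller than any power of $\delta$. The ring potential still couples momenta up to a large power of $\delta^{-1}$. In Section \ref{sec:rg} we remove these by finitely many unitary transformations, a rigorous version of the similarity renormalization of G{\l}azek and Wilson \cite{GW}.

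In Section \ref{sec:wick} we write the Heisenberg equation in the basis of Wick polynomials of the interacting Gibbs state, following \cite{LM} (see \cite{LP} for operators). In Section \ref{sec:kin} we solve it approximately. An observable branches into ever more legs, and recollisions are controlled by smoothing estimates in the spirit of \cite{Kato,IO}. A splitting into diagonal and off-diagonal terms like ours is used for stochastic equations in \cite{CGT}. An artificial damping, related to the partial time integration in \cite{EY}, stops the branching after $O(\ln\ln\delta^{-1})$ generations. Section \ref{sec:concl} completes the proof; for (c) we use the projection onto conserved quantities \cite{Spohn}.

\smallskip\noindent\emph{Notation.} We fix a smooth even $\chi:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and $0$ outside $[-2,2]$, and write $\chi(k)=\chi(|k|)$. The creation and annihilation operators in a normal ordered monomial are its \emph{legs}. For a polynomial $F$, we obtain $F^\kappa$ by multiplying every leg by $\chi(k/\kappa)$. We put $H_0=\sum\eps(k)a^*_{k,s}a_{k,s}$. Throughout, $\delta$ is small.

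\section{Step 1. Reduction to a soft interaction}\label{sec:soft}

For a Hamiltonian $H$ let $\Xi_t(H)=Z^{-1/2}\ee^{-(\beta/2+\ii t)H}$. It has Hilbert--Schmidt norm $1$, and $\cC(A,B;t)=\Tr[\Xi_tA^*\Xi_t^*B]$. Hence
\begin{equation}\label{XiC}
|\cC_H(A,B;t)-\cC_{H'}(A,B;t)|\le2\|A\|\,\|B\|\,\|\Xi_t(H)-\Xi_t(H')\|_2 .
\end{equation}

Let $b=\delta^{\gamma_b}$. Let $0\le f\le1$ solve the zero-energy scattering equation for $V$ in the disc of radius $b$, with $f=1$ outside. Then \cite{LY}
\begin{equation}\label{scat}
-2\Delta f+Vf=W,\qquad W=\lambda\sm,\qquad \lambda=\frac{4\pi}{\ln(b/a)}=8\pi\delta(1+o(1)),
\end{equation}
in the sense of forms, where $\sm$ is the uniform probability measure on the circle $|x|=b$. Let $\bW=\sum_{i<j}W(x_i-x_j)$ and $\kappa_0=\delta^{-\gamma_0}$.

\begin{prop}\label{soft}
Let $D>0$. If $\gamma_b$, and then $\gamma_0$, are large enough, then $H^{(0)}=H_0+\bW^{\kappa_0}$ satisfies $\|\Xi_t(H)-\Xi_t(H^{(0)})\|_2\le\delta^D$ for $|t|\le L^2$.
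\end{prop}

\subsection{Form bounds}

We work with $1\le N\le L^3$ particles and take $\gamma_b$ so large that $N\le b^{-1}$. Let $-\Delta$ be the total kinetic energy, $\cG=(-\Delta+N)^{-1}$, and $\|\Phi\|_1=\|\cG^{-1/2}\Phi\|$.

The restriction to a circle is bounded on $H^{3/4}$, so
\[
\|\cG^{1/2}(\bW-\bW^{\kappa_0})\cG^{1/2}\|\le CN^2b^{-C}\kappa_0^{-1/4}.
\]
We choose $\gamma_0$ so that this is at most $b$.

In $\bW^{\kappa_0}$, split the field into $O(\ln\kappa_0)$ pieces $a_i(x)$ with momenta $|k|\sim2^i$, $i\ge0$. Then $\|a_i(y)\|\le C2^i$. For $i\le j$ it follows that
\[
\iint W(x-y)\|a_i(y)a_j(x)\Phi\|^2\le C\lambda4^j\int\|a_j(x)\Phi\|^2\le C\lambda\|\Phi\|_1^2 .
\]
Thus $\bW^{\kappa_0}\le C\lambda(\ln\kappa_0)^4\cG^{-1}$, and on antisymmetric functions
\begin{equation}\label{small}
\|\cG^{1/2}\bW\cG^{1/2}\|\le\delta^{1/2}.
\end{equation}

\subsection{The Jastrow factor}

Let $1_{ij}$ be the characteristic function of $|x_i-x_j|\le b$, and put
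\[
\ft(\Phi)=\max_{i<j}\big(\|1_{ij}\Phi\|+\|1_{ij}\nabla\Phi\|\big),
\]
where $\nabla$ is the gradient in all variables.

\begin{lemma}\label{jas}
If $\Phi=(-\Delta+\bW+N)^{-1}h$, then $\|(H_N+N)^{-1}h-\Phi\|\le CN^4\,\ft(\Phi)$.
\end{lemma}

\begin{proof}
For $u\in H^1(\Lambda)$ we have $\int W|u|^2\le C\lambda|\ln b|\,\|u\|^2_{H^1}$. Testing \eqref{scat} with $f|u|^2$ gives $\int(|\nabla f|^2+Vf^2)|u|^2\le\int W|u|^2+4\int|\nabla u|^2$. Together,
\begin{equation}\label{hardy}
\int\big(W+|\nabla f|^2+Vf^2\big)|u|^2\le C\|u\|_{H^1}^2 .
\end{equation}
Let $f_{ij}=f(x_i-x_j)$, $F=\prod_{i<j}f_{ij}$, and let $F_{ij}$ be the same product without $f_{ij}$. By \eqref{hardy}, $F\Phi$ lies in the form domain of $H_N$. Take $\Psi$ in this domain, and test \eqref{scat} in the variable $x_i-x_j$ with $\bar\Psi\Phi F_{ij}$. This gives
\begin{multline*}
\jb{\Psi,(H_N+N)F\Phi}-\jb{\Psi,h}=\int(F-1)(\nabla\bar\Psi\cdot\nabla\Phi+N\bar\Psi\Phi)\\
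+\sum_{i<j}\int W_{ij}(F_{ij}-1)\bar\Psi\Phi-\sum_{i<j}\int\bar\Psi\,\nabla f_{ij}\cdot(\nabla_i-\nabla_j)(\Phi F_{ij}).
\end{multline*}
We have $1-F\le\sum1_{kl}$ and $1-F_{ij}\le\sum_{\{k,l\}\ne\{i,j\}}1_{kl}$, and $\nabla f_{ij}$ is supported in $1_{ij}$. For two distinct pairs, one of $i,j$ is not in $\{k,l\}$. Applying \eqref{hardy} in that variable yields
\[
\int1_{kl}\big(W_{ij}+|\nabla f_{ij}|^2\big)|\Phi|^2\le C\ft(\Phi)^2 .
\]
With \eqref{hardy} also applied to $\Psi$, the right side of the identity is at most $CN^4\|\Psi\|_1\ft(\Phi)$. Now choose $\Psi=F\Phi-(H_N+N)^{-1}h$, and use $\|(1-F)\Phi\|\le N^2\ft(\Phi)$.
\end{proof}

\subsection{Regularity for the soft interaction}

\begin{lemma}\label{reg}
For each $m\ge1$ there are $C,c>0$, independent of $\gamma_b$, such that $\Phi=(-\Delta+\bW+N)^{-1}h$ satisfies $\ft(\Phi)\le C(\delta^{m/2}+L^Cb^c)\|h\|$.
\end{lemma}

\begin{proof}
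By \eqref{small}, $\Phi=\sum_{j<m}(-\cG\bW)^j\cG h$ up to an error of $\|\cdot\|_1$-norm $\delta^{m/2}\|h\|$. We estimate the finitely many terms without using antisymmetry. Powers of $N$ and $|\ln b|$ are absorbed into $L^C$.

For a pair $kl$, call $\frac12(x_k+x_l)$ and the other positions tangential variables, and let $p'$ be their momenta. Let $\bar\Phi_{kl}$ be the average of $\Phi$ over the circle $|x_k-x_l|=b$, a function of the tangential variables. For $0<\alpha\le\frac12$ consider functions of the form
\begin{equation}\label{class}
u=\cG h_0+\sum_{k<l}\cG(\sm_{kl}\xi_{kl}),\qquad \|h_0\|+\sum\|\xi_{kl}\|_{H^\alpha}\le1,
\end{equation}
where $\xi_{kl}$ depends on the tangential variables. We claim that
\begin{equation}\label{claim}
\ft(u)\le L^Cb^{\alpha/2},\qquad\|\bar u_{ij}\|_{H^{\alpha/2}}\le L^C .
\end{equation}
For $\cG h_0\in H^2$ this follows from the Sobolev and trace inequalities.

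Let $u=\cG(\sm_{kl}\xi)$. Its Fourier coefficients are bounded by $C\jb p^{-2}|J_0(b|p_k-p_l|/2)\hat\xi(p')|$. Summing over $p_k-p_l$ and using the decay of the Bessel function, we get
\begin{equation}\label{mixed}
\|\jb p^r\jb{p'}^{1-r+\alpha}\hat u\|\le L^C\|\xi\|_{H^\alpha},\qquad r\in\{\alpha/2,1\}.
\end{equation}

Suppose first that $j\notin\{k,l\}$, so that $|p_j|\le|p'|$. The case $r=\alpha/2$ provides $1+\alpha/2$ derivatives in $x_j$, which suffice to take the trace on the pair $ij$, and $\alpha/2$ further derivatives in all variables. The case $r=1$ shows that $u$ and $\nabla u$ are $H^\alpha$ in $x_j$. Since $H^\alpha(\Lambda)\subset L^{2/(1-\alpha)}(\Lambda)$, multiplication by $1_{ij}$ gains a factor $b^\alpha$.

Now let $ij=kl$. Then $\bar u_{kl}$ is obtained from $\xi$ by a Fourier multiplier bounded by $C|\ln b|$. By \eqref{mixed}, the part of $\xi$ with $|p'|>b^{-1/2}$ contributes at most $L^Cb^{\alpha/2}$ to $\|u\|_{H^1}$. For fixed $|p'|\le b^{-1/2}$, the dependence on $z=x_k-x_l$ in the disc $|z|\le b$ is given by a constant times $I_0(\varpi|z|)K_0(\varpi b)$, with $\frac12\le\varpi^2\le C/b$. The periodic images add exponentially small terms. This function and its gradient are $O(|\ln b|)$. The tangential gradient costs $b^{-1/2}$, and the disc has area $\pi b^2$. This proves \eqref{claim}.

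The trace and Poincar\'e inequalities on the disc give $\int\sm_{ij}|u-\bar u_{ij}|^2\le C\ft(u)^2$. Hence
\[
\cG\bW u=\lambda\sum\cG(\sm_{ij}\bar u_{ij})
\]
up to an error of $\|\cdot\|_1$-norm $L^C\ft(u)$. Moreover, $\cG\bW$ has norm at most $L^C$ with respect to $\|\cdot\|_1$. By induction, $(\cG\bW)^j\cG h$ is $L^C\|h\|$ times a function \eqref{class} with $\alpha=2^{-j-1}$, up to an error $L^Cb^c\|h\|$. Now apply \eqref{claim} once more.
\end{proof}

\begin{proof}[Proof of Proposition \ref{soft}]
Choosing $m$ and then $\gamma_b$ large, we find that $(H_N+N)^{-1}$ and $(-\Delta+\bW^{\kappa_0}+N)^{-1}$ differ in norm by at most $\delta^{D'}$ for $N\le L^3$. Here $D'$ is as large as we wish. For $0\le E\le E'\le\infty$ and $\Re z=\beta/2$,
\[
|\ee^{-zE}-\ee^{-zE'}|\le C(1+|z|)(E+N)^2\ee^{-\beta E/2}\big|(E+N)^{-1}-(E'+N)^{-1}\big| .
\]
Expanding in the two eigenbases, we see that these sectors contribute to $\|\ee^{-zH}-\ee^{-zH^{(0)}}\|_2^2$ at most $C(1+|z|)^2\delta^{2D'}$ times the sum of $\Tr(H_N+N)^4\ee^{-\beta H}$ and its analogue for $H^{(0)}$.

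Both Hamiltonians dominate $H_0$ and have $Z\ge1$. So in both Gibbs states the probability of $H_N+N>u$ is at most $\ee^{CL^2-cu}$. The fourth moments are therefore $O(L^8)$, and the sectors $N>L^3$ are negligible. The case $t=0$ compares the two partition functions, and the claim follows.
\end{proof}

From now on $A$ and $B$ are observables as in Theorem \ref{main}. Their norm is at most $CL^2$ for $N\le L^3+1$. By the last estimate, the Gibbs probability of finding a particle with momentum above $\kappa_0$ is $O(L^2\kappa_0^{-2})$. For $D$ and $\gamma_0$ large, \eqref{XiC} thus gives
\begin{equation}\label{step1}
\cC_H(A,B;t)=\cC_{H^{(0)}}(A^{\kappa_0},B^{\kappa_0};t)+o(1),\qquad|t|\le L^2 .
\end{equation}

\section{Step 2. Elimination of high momenta}\label{sec:rg}

\subsection{Local norms}

We consider normal ordered polynomials $F$ of bounded degree whose legs have momenta $|k|\le2\kappa$, with $\kappa\ge1$. Their kernels $f_n(x_1,\dots,x_n)$ are required to be translation invariant up to a phase $\ee^{\ii q\cdot x}$. We put
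\[
|F|_\kappa=\sum_n\kappa^n\sum_{\rm spins}\int|f_n|\,\big(1+\operatorname{diam}\{x_1,\dots,x_n\}\big)^{10}\,\dd x_2\cdots\dd x_n .
\]
Each leg has operator norm $O(\kappa)$. In a commutator, the first contraction is a convolution, and every further one costs $C\kappa^2$ by Bernstein's inequality. If $F$ is even, then
\begin{equation}\label{loc}
\begin{gathered}
\|F'\|\le CL^2|F'|_\kappa,\qquad|[F,F']|_\kappa\le C\kappa^{-2}|F|_\kappa|F'|_\kappa,\\
|\ee^{\ii tH_0}F\ee^{-\ii tH_0}|_\kappa\le C(1+|t|\kappa^2)^C|F|_\kappa .
\end{gathered}
\end{equation}
If $1\le\kappa'\le\kappa$ and all terms of $F$ have at least $n_0$ legs, then
\begin{equation}\label{cut}
|F^{\kappa'}|_{\kappa'}\le C(\kappa'/\kappa)^{n_0}|F|_\kappa .
\end{equation}

Put $K=|\ln\delta|^2$. Write $i=(k_i,s_i)$, and let $E$ be as in \eqref{defL}. With a large constant $C_*$, define
\begin{equation}\label{defw}
\begin{gathered}
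V_*=\frac1{4L^2}\sum_{k_1+k_2=k_3+k_4}w\;a_1^*a_2^*a_4a_3,\\
w=\chi\Big(\frac{C_*E}{K^2}\Big)\prod_{i=1}^4\chi\Big(\frac{k_i}K\Big)\,(\delta_{s_1s_3}\delta_{s_2s_4}-\delta_{s_1s_4}\delta_{s_2s_3}).
\end{gathered}
\end{equation}

\begin{prop}\label{eff}
There are polynomials $V',A',B'$ of degree bounded uniformly in $\delta$, with momenta $|k|\le2K$ and
\[
|V'|_K\le\delta^{19/10},\qquad|LA'|_K+|LB'|_K\le\delta^{9/10},
\]
such that $H_{\rm eff}=H_0+\lambda V_*+V'$ satisfies, uniformly in $|t|\le L^2$,
\[
\cC_H(A,B;t)=\cC_{H_{\rm eff}}(A^K+A',B^K+B';t)+o(1).
\]
The polynomial $V'$ is self-adjoint. It commutes with the particle number, translations, parity and spin rotations. The polynomials $A',B'$ carry the same momentum and charge as $A,B$.
\end{prop}

\subsection{Two lemmas}

\begin{lemma}\label{comp}
Let $H'-H''=F$ be bounded, let $\rho',\rho''$ be the Gibbs states, and suppose that $\|F\rho'^{1/2}\|_2+\|F\rho''^{1/2}\|_2\le\epsilon$. Then $\|\Xi_t(H')-\Xi_t(H'')\|_2\le|t|\epsilon+C\epsilon^{1/4}$.
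\end{lemma}

\begin{proof}
The two relative entropies of $\rho'$ and $\rho''$ add up to $\beta\Tr(\rho''-\rho')F\le\beta\epsilon$. The Pinsker and Powers--St{\o}rmer inequalities give $\|\rho'^{1/2}-\rho''^{1/2}\|_2\le C\epsilon^{1/4}$. Duhamel's formula gives $\|(\ee^{-\ii tH'}-\ee^{-\ii tH''})\rho'^{1/2}\|_2\le|t|\epsilon$.
\end{proof}

The \emph{energy transfer} of a monomial is the sum of $|k|^2$ over its creation legs minus the sum over its annihilation legs. For an integer $M$ we choose $C_*=2(16(M+1))^{2M+2}$.

\begin{lemma}\label{tail}
Let $K\le\kappa'\le\kappa\le\delta^{-1/5}\kappa'$, $\kappa\le\kappa_0$ and $\Omega=\kappa'^2/C_*$. Let $\tilde V$ be a self-adjoint, translation invariant sum of $m$-body terms, $2\le m\le M+1$. Assume that $|\tilde V|_\kappa\le C\kappa^4\delta$ and that the energy transfer is at most $2\Omega$ in modulus. Then, in the Gibbs state of $H_0+\tilde V$, the expected number of particles with $|k|\ge\kappa'/(8(M+1))$ is at most $CL^2\kappa^2\delta^M$.
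\end{lemma}

\begin{proof}
Let $\omega$ be this state and $\tilde n_k=\omega(a_k^*a_k)$; we suppress the spin. The energy--entropy inequality \cite[Theorem 5.3.15]{BR}, applied to $a_k$, gives
\[
\beta\eps(k)\tilde n_k+\beta\,\omega(a_k^*[a_k,\tilde V])\le-\tilde n_k\ln\tilde n_k\le\tfrac\beta2|k|^2\tilde n_k+\ee^{-\beta|k|^2/2}.
\]
Let $r_p=(4\sqrt{M+1})^p\sqrt{2\Omega}$, so that $r_{2M+2}=\kappa'$. Put $\theta_p(k)=1-\chi(k/r_p)$ and $\mathfrak n_p=\sum_k\theta_p(k)\tilde n_k$. Multiply the inequality by $\theta_p(k)$ and sum over $k$.

The interaction term becomes $\tilde V$ with a factor $\theta_p$ on one creation leg. By the bound on the energy transfer, some annihilation leg then has $|k|>2r_{p-1}$. By telescoping the product of $\chi(k/r_{p-1})$ over the annihilation legs, we may therefore insert $\theta_{p-1}$ on one of them. We apply the Cauchy--Schwarz inequality to these two legs and bound the others in norm. The interaction term is then at most $C\delta\kappa^2\mathfrak n_{p-1}$.

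Since $r_p^2\ge2K^2/C_*$, the Gaussian terms are smaller than any power of $\delta$. Hence
\[
\mathfrak n_p\le C\delta\kappa^2\Omega^{-1}\mathfrak n_{p-1}+O(\delta^\infty)\le\delta^{1/2}\mathfrak n_{p-1}+O(\delta^\infty).
\]
As $\mathfrak n_0\le CL^2\kappa^2$ and $2r_{2M}=\kappa'/(8(M+1))$, the claim follows.
\end{proof}

\subsection{Proof of Proposition \ref{eff}}

We first choose $M$ large, depending on $\gamma_L$ and $\gamma_0$, and then $\vartheta>0$ small, depending on $M$. Take a geometric sequence $\kappa_0>\kappa_1>\dots>\kappa_I=K$ with $\delta^{-\vartheta/2}\le\kappa_i/\kappa_{i+1}\le\delta^{-\vartheta}$. The number $I$ is bounded uniformly in $\delta$.

At scale $\kappa=\kappa_i$ we shall have a Hamiltonian $H_0+\sum_{j=1}^MV_j$ and an observable $A^\kappa+\sum_{j=1}^MA_j$, and likewise for $B$. The index $j$ counts the order in $W$. The term $V_j$ consists of $m$-body terms with $2\le m\le j+1$. If $A$ has $n_0$ legs, then $A_j$ has between $n_0$ and $n_0+2j$ legs. The inductive bounds are
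\begin{equation}\label{ind}
|V_j|_\kappa\le C\kappa^4\delta^{j-c_j\vartheta},\qquad|LA_j|_\kappa\le C\kappa^{n_0}\delta^{j-c_j'\vartheta},
\end{equation}
where $c_1=0$, and $c_j,c'_j$ do not depend on $i$ or $\vartheta$. At $i=0$ they hold with $V_1=\bW^{\kappa_0}$ and all other terms zero.

Let $\kappa'=\kappa_{i+1}$ and $\Omega=\kappa'^2/C_*$. Let $F^{\rm res}$ and $S(F)$ be obtained from $F$ by multiplying its kernel by $\chi(E/\Omega)$ and $(1-\chi(E/\Omega))/E$, respectively, where $E$ is the energy transfer. Then $[H_0,S(F)]=F-F^{\rm res}$. Both are averages of $\ee^{\ii tH_0}F\ee^{-\ii tH_0}$ against functions that decay rapidly on the scale $|t|\sim\Omega^{-1}$. By \eqref{loc},
\[
|F^{\rm res}|_\kappa+\kappa^2|S(F)|_\kappa\le C\delta^{-C\vartheta}|F|_\kappa .
\]

We construct an anti-self-adjoint $S=\sum_{j=1}^MS_j$ order by order. The term of order $j$ in $\ee^S(H_0+\sum V_j)\ee^{-S}$ is $F_j-[H_0,S_j]$. Here $F_j-V_j$ is a finite sum of nested commutators of the $S_l$, $V_l$ and $[H_0,S_l]$ with $l<j$. We set $S_j=S(F_j)$, which leaves $F_j^{\rm res}$. We then define $V_j^{\rm new}=(F_j^{\rm res})^{\kappa'}$. The new $A_j$ is the term of order $j$ in the conjugated observable, cut at $\kappa'$.

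Let us check \eqref{ind} at scale $\kappa'$. For the part of $V_j^{\rm new}$ that is linear in $V_j$, apply the cutoff first and $\chi(E/\Omega)$ afterwards. Since $\kappa'^2/\Omega=C_*$, this part obeys \eqref{ind} with no further power of $\delta$ lost, by \eqref{loc} and \eqref{cut}. The commutators involve only lower orders and lose $\delta^{-C\vartheta}$. So $c_j$ can be chosen recursively in $j$, independently of $i$. The same holds for $c_j'$. We take $\vartheta$ so small that all exponents $C\vartheta$ that occur, up to order $M+1$, are below $1/20$.

It remains to see that one step changes $\cC$ by $o(1)$. The conjugation does not change it at all. By Taylor's formula and \eqref{loc}, the terms of order greater than $M$ have operator norm at most $CL^2\kappa^4\delta^M$.

Put $\tilde V=\sum F_j^{\rm res}$. Lemma \ref{tail} applies to both $\tilde V$ and $\tilde V^{\kappa'}$. Each monomial of $\tilde V-\tilde V^{\kappa'}$ has a leg with $|k|\ge\kappa'$. By the bound on the energy transfer, it has an annihilation leg with $|k|\ge\kappa'/(4(M+1))$. Inserting smooth cutoffs as before, we obtain the hypothesis of Lemma \ref{comp} with $\epsilon\le C(L\kappa_0)^C\delta^{M/2}$, where the exponent $C$ does not depend on $M$.

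In the same way, each monomial removed from an observable has a leg with $|k|\ge\kappa'$. This leg can be moved next to $\Xi_t$ or $\Xi_t^*$, where Lemma \ref{tail} applies. For $M$ large, \eqref{XiC} and Lemma \ref{comp} show that all these changes are $o(1)$.

After $I$ steps, all cutoffs in $V_1$ except those of the last step equal $1$ on its support. Since $\hat W(p)=\lambda J_0(b|p|)$, we get $V_1=\lambda V_*$ up to an error $O(bK^C)$. All symmetries were preserved. With \eqref{step1} and \eqref{ind}, the proposition follows. \qed

\section{Step 3. Wick polynomials}\label{sec:wick}

From now on $H=H_{\rm eff}$. We write $\omega$ for its Gibbs state, $\alpha_t(F)=\ee^{\ii tH}F\ee^{-\ii tH}$, and $\|F\|_\omega=\omega(F^*F)^{1/2}$. Each $\alpha_t$ is an isometry for this norm. Put
\[
\ell=\lceil\ln\ln\delta^{-1}\rceil,\qquad T'=T/\delta^2 .
\]
The notation $x\lesssim y$ means $x\le\exp(C\ell^C)\,y$. All polynomials below have $O(\ell)$ legs. So factors such as $K^{C\ell}$, $(C\ell)!$ and $\ln T'$ are $\lesssim1$, and so is a product of $O(\ell)$ such factors. On the other hand, $\exp(C\ell^C)\delta^c\to0$ for every $c>0$.

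\subsection{The Gibbs state}

The \emph{size} of a translation invariant kernel is its $L^1$ norm with one variable fixed.

\begin{lemma}\label{gibbs}
For the fields cut at $5K$, the cumulants of $\omega$ of order $4\le m\le C\ell$ have size $\lesssim\delta$. The function $\tilde n(k)=\omega(a_{k,s}^*a_{k,s})$ differs from $n$ by a kernel of size $\lesssim\delta$. Moreover, $|\tilde n(k+q)-\tilde n(k)|\lesssim|q|+\delta^{19/10}$.
\end{lemma}

\begin{proof}
We use \cite[Theorem 1]{Sal}. It concerns a finite lattice system whose free covariance has determinant bound $\mathsf d$ and decay constant $\mathsf a$. The interaction $v$ conserves the particle number, and $\|v\|$ denotes the sum over $m$ of $(3\mathsf d)^{2m}$ times the size of its $m$-body kernel. If $4\mathsf a\mathsf d^{-2}\|v\|\le1$, then the cumulant of order $2m\ge4$ has size at most $2(m!)^2(\mathsf a/\mathsf d)^{2m}\|v\|$. The same bound with $m=1$ holds for the change of the two-point function. By Section 3 of that paper, the expansion in $v$ converges geometrically.

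Modes with $|k|>2K$ are decoupled. So we may discard those outside a square of side about $40K$, and modify $\eps$ for $|k|>10K$ to a smooth periodic function. This gives a lattice system with $\mathsf d^{\pm1},\mathsf a\le K^C$ (see \cite{PS} for $\mathsf d$), and $\|v\|\lesssim\delta$. The first two claims follow.

For the last one, the term of first order in $\lambda V_*$ in $\tilde n$ is $-\beta n(1-n)$ times the Hartree--Fock self-energy, which is smooth. The rest is $\lesssim\delta^{19/10}$.
\end{proof}

A leg has a position $x$, a spin $s$ and a \emph{type} $e=\pm$. We write $z=(x,s,e)$, with $\psi(z)=a^*_s(x)$ for $e=+$ and $\psi(z)=a_s(x)$ for $e=-$. A \emph{kernel} $X$ is a finite sum of antisymmetric functions of $z_1,\dots,z_n$, $n\ge1$, with momenta $|p_a|\le5K$. We write $\|X\|$ for its $L^2$ norm.

With Grassmann sources $\eta$, put
\[
\mathcal E(\eta)={:}\exp\textstyle\int\eta\psi{:},\qquad\cK(\eta)=\ln\omega(\mathcal E(\eta)),\qquad\cW(\eta)=\ee^{-\cK(\eta)}\mathcal E(\eta).
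\]
The Taylor coefficients of $\cW$ define the Wick polynomials $\sW(X)$. They are normalized so that the leading term is $(n!)^{-1/2}\int X\,{:}\psi(z_1)\cdots\psi(z_n){:}$.

Let $g_a=1-n(p_a)$ for a leg of type $+$ and $g_a=n(p_a)$ for a leg of type $-$. Let $G$ be multiplication by $\prod_ag_a$, and put $\|X\|_G^2=\jb{X,GX}$.

A \emph{vertex} of type $m\to m'$ replaces $m$ legs of $X$ by $m'$ legs by means of a translation invariant kernel with momenta $O(K)$. It is summed over the choices of the legs and antisymmetrized. Its operator norm is $\lesssim$ its size.

\begin{lemma}\label{norm}
$|\omega(\sW(X)^*\sW(X'))-\jb{X,GX'}|\lesssim\delta\|X\|\|X'\|$.
\end{lemma}

\begin{proof}
We have $\omega(\cW(\eta)\cW(\eta'))=\exp[\cK(\eta+\eta')-\cK(\eta)-\cK(\eta')+c(\eta,\eta')]$, where the bilinear form $c$ comes from the anticommutator. So the expectation is a sum over partitions of all legs into blocks, each of which meets both factors. The partitions into pairs give $\jb{X,GX'}$ with $\tilde n$ in place of $n$. Every larger block is a vertex of size $\lesssim\delta$, by Lemma \ref{gibbs}.
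\end{proof}

A polynomial $F$ that is odd, or has momentum $q\ne0$, has no constant term in its expansion into Wick polynomials. Lemma \ref{norm} then gives
\begin{equation}\label{fluct}
\|F\|_\omega+\|F^*\|_\omega\lesssim|LF|_K .
\end{equation}

\subsection{The generator}

For a set of $m$ legs let $c_m=\prod g_a-(-1)^m\prod(1-g_a)$. Note that $c_2=n(p_b)-n(p_a)$ if $a$ has type $+$ and $b$ has type $-$.

\begin{lemma}\label{gen}
We have $[H,\sW(X)]=\sW(\sH X)$, where
\[
\sH=\sE+\lambda(\sA_++\sA_0+\sA_-)+\sA'+\sR
\]
has the following properties.
\begin{enumerate}
\item[(a)] $\sE=\sum_ae_a\tilde\eps(p_a)$. The function $\tilde\eps$ is real and even, and it extends to $\R^2$ with $\|\tilde\eps-\eps\|_{C^{10}}\lesssim\delta$.
\item[(b)] $\sA_+,\sA_0,\sA_-$ are vertices of type $1\to3$, $2\to2$, $3\to1$, of size $\lesssim1$. The vertex $\sA_+$ replaces a leg $\psi$ by the kernel of $[V_*,\psi]$. The vertex $\sA_0$ preserves types and contains the factor $c_2$ on its inputs. Finally, $\sA_-$ is $\sA_+^*$ with the factor $c_3$ on its inputs.
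\item[(c)] $\sA'$ is a sum of vertices with at least three, and boundedly many, outputs. $\sR$ is a sum of vertices with at least two inputs. Both have size $\lesssim\delta^{19/10}$.
\item[(d)] If $X$ is the kernel of $N_q(\phi)$, with $\phi\in C_c^\infty$ and $|q|\le C\delta^2$, then $\|(\lambda\sA_0+\sR)X\|\lesssim\delta^{29/10}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Normal ordering gives $[H,\mathcal E]=\mathcal P(\eta,\partial_\eta)\mathcal E$, with a polynomial $\mathcal P$ each of whose monomials contains a factor $\eta$. Hence
\[
[H,\cW]=\mathcal P(\eta,\partial+\partial\cK)\cW=\sum_{m'\ge0}\mathcal P_{m'}(\eta)\,\partial^{m'}\cW .
\]
Apply $\omega$. Since $\omega(\cW)\equiv1$ and $\omega$ is stationary, we find $\mathcal P_0=0$. So every remaining term has at least one output.

In such a term, each leg of $H$ is either an output, or is contracted with an input by the anticommutator, or lies in a cumulant with other legs of $H$ and with inputs. At least one anticommutator occurs.

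The terms $1\to1$ give the real function $\tilde\eps(k)=\omega(\{[H,a^*_{k,s}],a_{k,s}\})$. Both free legs belong to $H$, so the kernel of $\tilde\eps-\eps$ inherits the weight $(1+|x|)^{10}$ from $|\cdot|_K$. Integrating this kernel against $\ee^{-\ii p\cdot x}$ over $[-L/2,L/2]^2$ gives the extension in (a).

The terms without higher cumulants are those of Wick's theorem for a quasi-free state. There, $m$ contractions with $X$ give the factor $\prod g_a$ in the product $V_*\sW(X)$, and $(-1)^m\prod(1-g_a)$ in the opposite product, with $\tilde n$ in place of $n$. Replacing $\tilde n$ by $n$ defines $\sA_+,\sA_0,\sA_-$ for $m=1,2,3$. The relation between $\sA_\pm$ follows from $V_*=V_*^*$.

Every other term contains $V'$, or else $\lambda$ times $\tilde n-n$ or a higher cumulant. So it has size $\lesssim\delta^{19/10}$. We put it into $\sA'$ if it has at least three outputs, and into $\sR$ otherwise.

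In (d) only terms $2\to2$ occur. If both inputs are paired with legs of $H$, the term carries the factor $\tilde n(k)-\tilde n(k+q)\lesssim\delta^{19/10}$ in addition to the coupling $\delta$. Otherwise one input lies in a cumulant with at least three legs of $H$. Such a term comes from $V'$ and has size $\lesssim\delta^{19/10}\cdot\delta$.
\end{proof}

\subsection{The golden rule}\label{sec:gold}

We use the following standard fact. Let $\Phi$ be a function on $\R^m$, $m\le4$, whose Hessian is uniformly close to a fixed invertible matrix and whose derivatives of orders $3$ to $10$ are bounded. Let $h$ be supported in a ball of radius $CK$, with derivatives $\lesssim1$. Then
\begin{equation}\label{sp}
\sup_x\Big|\int\ee^{\ii(t\Phi(p)+x\cdot p)}h(p)\,\dd p\Big|\lesssim\jb t^{-m/2}.
\end{equation}
To see this, square the modulus, write the second variable as $p+p'$, and integrate by parts in $p$, where the gradient of the phase is at least $c|t||p'|$. For $|t|\le T'$, the bound also holds for normalized sums over $\Lambda^*$. This follows by Poisson summation: since $L\ge\delta^{-10}$, all terms but one are non-stationary and negligible.

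Let $\sE_0=\sum_ae_a\eps(p_a)$. For $\sA=\sA_-$ and $\sA=\sA_+^*G$ consider
\begin{equation}\label{gold}
\int_0^\infty\sA\,\ee^{\ii u\sE_0}\sA_+\ee^{-\ii u\sE_0}\,\dd u .
\end{equation}
Its \emph{diagonal part} consists of the terms in which $\sA$ absorbs exactly the three legs created by $\sA_+$. We replace the sums in it by integrals. For $\sA=\sA_-$ the diagonal part is then $\Sigma=\sum_a\sigma_a$. For a leg of type $+$ and momentum $k_1$,
\[
\sigma(k_1)=\frac12\int_0^\infty\dd u\sum_{s_2,s_3,s_4}\int w^2\ee^{-\ii uE}c_3\,\dk_2\dk_3,\qquad c_3=n_2(1-n_3)(1-n_4)+(1-n_2)n_3n_4 .
\]
For a leg of type $-$ one takes the complex conjugate. For $\sA=\sA_+^*G$ the diagonal part is $\Sigma^G=\sum_a\sigma_a^G\prod_{b\ne a}g_b$. Here $\sigma^G$ has the product of the three factors $g$ of the created legs in place of $c_3$.

Since $E=2(k_3-k_1)\cdot(k_4-k_1)$, the integrands are $\lesssim\jb u^{-2}$ by \eqref{sp}, and $\sigma$ has derivatives $\lesssim1$. Taking real parts produces $\pi\delta_0(E)$. On $E=0$ we have
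\[
n_1n_2(1-n_3)(1-n_4)=(1-n_1)(1-n_2)n_3n_4,
\]
so that $c_3=n_2(1-n_3)(1-n_4)/(1-n_1)\le Cn_2$. Also $\int\delta_0(E)\,\dd k_3=\pi/2$, and $\sum_{s_2,s_3,s_4}w^2\to2$ on $E=0$. Therefore
\begin{equation}\label{sig}
0\le\Re\sigma\le C,\qquad\Re\Sigma^G=G\Re\Sigma,\qquad(8\pi)^2\Re\sigma\to\nu/2\ \text{ locally uniformly},
\end{equation}
with $C$ independent of $K$.

Now let $X$ be the kernel of $N_q(\phi)$, with $\phi\in C_c^\infty$ and $|q|\le C\delta^2$. Its two legs stay together, so all terms of \eqref{gold} matter. \emph{For such $X$} we define $\Sigma X$ and $\Sigma^GX$ by the full expression \eqref{gold}, integrated up to $u_0=\delta^{-1/4}$.

We may set $q=0$ and replace sums by integrals, with errors $\lesssim u_0^2(|q|+L^{-1})$. Then $\sA_+X$ has the kernel $-w\Delta\phi$, where $\Delta\phi=\phi(1)+\phi(2)-\phi(3)-\phi(4)$. The leg that $\sA_-$ leaves uncontracted is of type $+$ or $-$, and these two cases give the phases $\ee^{\pm\ii uE}$. Up to the stated errors, $\Sigma X$ is therefore the kernel of $N_q(\phi^\sharp)$, where
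\[
\phi^\sharp(1)=\int_0^{u_0}\dd u\sum_{s_2,s_3,s_4}\int w^2\cos(uE)\,c_3\,\Delta\phi\;\dk_2\dk_3 .
\]
Similarly, $\jb{X,\Sigma^GX}$ is the integral of $\frac14w^2|\Delta\phi|^2\ee^{\ii uE}(1-n_1)(1-n_2)n_3n_4$. By \eqref{sp} we may send $u_0\to\infty$, with an error $\lesssim u_0^{-1}$. We conclude that
\begin{equation}\label{pair}
(8\pi)^2\phi^\sharp\to\cL\phi\ \text{ boundedly and locally uniformly},\qquad|\Re\jb{X,\Sigma^GX}|\le C .
\end{equation}

\section{Step 4. Propagation up to the kinetic time}\label{sec:kin}

All times in this section lie in $[0,T']$. Let $U(t)=\exp t(\ii\sE-\lambda^2\sum_a\sigma_a)$. By \eqref{sig} it is a product of contractions, one for each leg. We write $U_S(t)$ for the product over a set $S$ of legs. We consider two kinds of trajectories $X_0(t)$.
\begin{enumerate}
\item[(I)] $X_0(t)=U(t)X_0(0)$, where $X_0(0)$ is the kernel of $a^*_{k,s}$.
\item[(II)] $X_0(t)$ is the kernel of $N_q(\phi_{\delta^2t})$, where $q/\delta^2\to Q$. The map $\tau\mapsto\phi_\tau$ is Lipschitz, independent of $\delta$, and takes values in a finite-dimensional subspace of $C_c^\infty$.
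\end{enumerate}

\begin{prop}\label{kin}
There is a kernel $X_>(t)$, all of whose components have at least three legs, such that $\|X_>(t)\|\lesssim1$ and
\[
\sup_{t\le T'}\big\|\alpha_t\sW(X_0(0))-\sW(X_0(t)+X_>(t))\big\|_\omega\le\mathcal R+o(1).
\]
Here $\mathcal R=0$ in case (I), and $\mathcal R=\int_0^T\|\partial_\tau\phi_\tau-(2\ii Q\cdot k-\cL)\phi_\tau\|_{\cH}\,\dd\tau$ in case (II).
\end{prop}

\subsection{Dispersion and smoothing}

Let $\varphi$ be the function on $\Lambda$ with Fourier coefficients $\chi(p/5K)$. For a set $S$ of legs and shifts $y=(y_a)_{a\in S}$, define the trace
\[
(R_SX)(x,\cdot)=\int\prod_{a\in S}\varphi(x+y_a-x_a)\;X\prod_{a\in S}\dd x_a .
\]
It does not act on spins and types. All estimates below are uniform in $y$, which we suppress.

We have $\|R_S\|\lesssim1$, and $\|R_SX\|\lesssim\sup_y\|R_{S_1}X\|$ for $S_1\subset S$. Every vertex is a superposition, with total weight $\lesssim$ its size, of operators $R_{S'}^*R_S$ combined with matrices in the discrete labels. Here $S$ is the set of inputs and $S'$ the set of outputs. In particular, $\sA_+X$ is a superposition of terms $R_{S'}^*F$, where $S'$ is a triple and $F$ is $X$ with one leg $i$, the parent, translated.

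\begin{lemma}\label{disp}
Let $S'$ be a triple, let $S$ be a pair or a triple, and suppose that $c=|S\cap S'|\ge1$. Then
\[
\|R_SU_S(t)R_{S'}^*F\|\lesssim\begin{cases}\jb t^{-c}\,\|R_{S\setminus S'}U_{S\setminus S'}(t)F\|&\text{if }S\not\subset S',\\ \jb t^{1-c}\,\|F\|&\text{if }S\subset S'.\end{cases}
\]
If $c=2$ and $S\setminus S'=\{a\}$, the left side is also $\lesssim\jb t^2\sup_y\|R_{\{i,a\}}F\|$.
\end{lemma}

\begin{proof}
Let $P_t$ denote any of the convolution kernels of the one-leg evolution with cutoffs. Then $\|P_t\|_2\lesssim1$, and $\|P_t\|_\infty\lesssim\jb t^{-1}$ by \eqref{sp}. Taking two derivatives of the symbol gives $\|P_t\|_1\lesssim\jb t^2$.

Let $x'$ be the position of the parent. If $S\ne S'$, then $R_SU_S(t)R^*_{S'}F$ is the bounded operator $R^*_{S'\setminus S}$, acting in $x'$, applied to
\[
\prod_{a\in S\cap S'}P_t(x-x'+y_a-y_a')\;\big(R_{S\setminus S'}U_{S\setminus S'}(t)F\big)(x',x,\cdot).
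\]
If $S\not\subset S'$, we bound each factor $P_t$ by its supremum. If $S$ is a pair in $S'$, the last factor does not depend on $x$, and we use $\|P_t\|_\infty\|P_t\|_2$. For the last claim, we integrate over $x'$ at fixed $x-x'$, and remove $U_{\{a\}}(t)$ at the cost $\|P_t\|_1$.

If $S=S'$, the operator is a Fourier multiplier in $x'$. Its symbol is a sum over two momenta. Up to small terms, the phase has the Hessian
\[
2\begin{pmatrix}e_1+e_3&e_3\\e_3&e_2+e_3\end{pmatrix}\otimes1,
\]
which is invertible for all $e_a=\pm1$. So \eqref{sp} gives $\jb t^{-2}$.
\end{proof}

Let $\Gamma,\Gamma'$ stand for operators of either of two kinds. The first is $R_S$ on the components in which $S$ contains two legs of the same type; this covers every triple. The second is $|P|^{1/2}R_S$ for a pair of opposite types with total momentum $P$.

For opposite types, $c_2$ is $P$ times a smooth function. So by Lemma \ref{gen}(b), $\sA_0$ is a superposition of operators $\Gamma'^*O\Gamma$ with $\|O\|\le1$. For $d\ge0$ put
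\[
(\cD F)(t)=\int_0^t\ee^{-\lambda^2d(t-t')}U(t-t')F(t')\,\dd t' .
\]

\begin{lemma}\label{kato}
With $L^2_t=L^2([0,T'])$,
\begin{gather*}
\|\Gamma U(t)X\|_{L^2_t}\lesssim\|X\|,\qquad\|\Gamma\cD\Gamma'^*F\|_{L^2_t}\lesssim\|F\|_{L^2_t},\\
\|(\cD\Gamma^*F)(t)\|^2\lesssim\int_0^t\ee^{-2\lambda^2d(t-t')}\|F(t')\|^2\,\dd t' .
\end{gather*}
The same bounds hold if $U$ acts only on a subset of the legs that contains the traced ones.
\end{lemma}

\begin{proof}
It suffices to prove the first bound for pairs. The operator $R_S\ee^{\ii t\sE_S}R_S^*$ is a multiplier in $P$. For equal types it is $\lesssim\jb t^{-1}$ by \eqref{sp}. For opposite types the phase is $\tilde\eps(p)-\tilde\eps(p-P)$. Its gradient is at least $|P|$ and its higher derivatives are $O(|P|)$, so the multiplier is $\lesssim\jb{t|P|}^{-2}$, up to negligible Poisson terms.

In both cases the symbol of $\Gamma\ee^{\ii t\sE_S}\Gamma^*$ has $L^1([-T',T'])$ norm $\lesssim1$. A $TT^*$ argument gives the first bound for $\ee^{\ii t\sE}$. Since $\lambda^2T'\|\sigma\|_\infty\lesssim1$, Duhamel's formula extends it to $U$ and $U^*$. The third bound is the dual of the one for $U^*$.

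For the second bound, decompose $\{t'<t\}$ into a strip $t-t'=O(1)$ and $O(\ln T')$ dyadic families of squares. Within each family, the squares have disjoint projections on both axes. On the strip we use $\|\Gamma\|\lesssim1$. On a square there is a time $t_0$ with $t'\le t_0\le t$. We factorize the propagator at $t_0$ and use the other two bounds.
\end{proof}

\subsection{The approximate solution}

Let $J=7\ell$. The damping rates $0\le d_j\le\delta^{-1/18}$ will be chosen in Lemma \ref{flux}. Let $\cD_j$ be $\cD$ with $d=d_j$. For $1\le j\le J$ define
\begin{equation}\label{ansatz}
Y_j=\cD_j(\ii\lambda\sA_+X_{j-1}),\qquad Z_j=\cD_j(\ii\lambda\sA_0Y_j+\ii\sA'X_{j-1}),\qquad X_j=Y_j+Z_j,
\end{equation}
and $X_>=\sum_{j=1}^JX_j$. The components of $X_j$ have between $3$ and $Cj$ legs. We monitor the three quantities
\begin{gather*}
\fb_j=\sup_t\|X_j(t)\|,\qquad\fq_j=\sup_{|S|=2}\ \sup_{t+u\le T'}\|R_SU_S(u)X_j(t)\|,\\
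\fo_j^2=\sup_{|S|=3}\ \sup_t\int_0^{T'-t}\|R_SU_S(u)X_j(t)\|^2\,\dd u .
\end{gather*}
The suprema include the shifts $y$. The last two measure how likely it is that legs meet again.

\begin{lemma}\label{bounds}
For $1\le j\le J$,
\[
\fb_j\lesssim\prod_{i\le j}(1+d_i)^{-1/2},\qquad\fq_j+\fo_j+\sup_t\|Z_j(t)\|+\|\Gamma Z_j\|_{L^2_t}\lesssim\delta^{9/10}.
\]
\end{lemma}

\begin{proof}
We have $\fb_0\le C$ and $\|X_{j-1}\|_{L^2_t}\le C\delta^{-1}\fb_{j-1}$. The outputs of $\sA_+$ and $\sA'$ contain a triple. So Lemma \ref{kato} gives
\begin{gather*}
\|Y_j(t)\|\lesssim(1+d_j)^{-1/2}\fb_{j-1},\qquad\|\Gamma Y_j\|_{L^2_t}\lesssim\fb_{j-1},\\
\|Z_j(t)\|+\|\Gamma Z_j\|_{L^2_t}\lesssim\delta^{9/10}\fb_{j-1}.
\end{gather*}
This proves the bounds on $\fb_j$ and $Z_j$. By Lemma \ref{kato} again, $Z_j$ contributes $\lesssim\delta^{9/10}$ to $\fq_j$ and $\fo_j$.

Now consider a term of $R_SU_S(u)Y_j(t)$ in which the triple $S'$ is created at time $t'$. The legs in $S$ evolve for the time $v=u+t-t'$.

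If $S\cap S'=\emptyset$, we apply the third bound of Lemma \ref{kato} to $S'$. The squared norm of the term is then
\[
\lesssim\lambda^2\int_0^t\|R_SU_S(v)X_{j-1}(t')\|^2\,\dd t' .
\]
So it contributes $\lesssim\fq_{j-1}$ to $\fq_j$, and $\lesssim\fo_{j-1}$ to $\fo_j$.

If $S$ meets $S'$, we use Lemma \ref{disp}. There are three cases.
\begin{itemize}
\item For a pair $S$, the norm is $\lesssim\lambda\int\jb v^{-1}\fb_{j-1}\,\dd t'\lesssim\delta$.
\item For a triple with $c\ge2$, it is $\lesssim\lambda\int\jb v^{-2}\fb_{j-1}\,\dd t'\lesssim\delta\jb u^{-1}$, which contributes $\lesssim\delta$ to $\fo_j$.
\item For a triple with $c=1$, it is $\lesssim\lambda\int\jb v^{-1}\fq_{j-1}\,\dd t'\lesssim\delta\fq_{j-1}$, which contributes $\lesssim\fq_{j-1}$ to $\fo_j$.
\end{itemize}
The cases that involve $\fq_{j-1}$ or $\fo_{j-1}$ need two legs besides the parent, so they do not occur for $j=1$. The lemma follows by induction.
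\end{proof}

\begin{lemma}\label{repl}
For $0\le j<J$,
\[
\lambda\int_0^{T'}\Big(\|\sA_-Y_{j+1}-\ii\lambda\Sigma X_j\|+\|\sA_+^*GY_{j+1}-\ii\lambda\Sigma^GX_j\|\Big)\dd t\lesssim\delta^{1/5}.
\]
\end{lemma}

\begin{proof}
Let $\sA$ be $\sA_-$ or $\sA_+^*G$. It is a vertex that absorbs a triple $S$, followed by a contraction on the other legs. We have
\[
\sA Y_{j+1}(t)=\ii\lambda\int_0^t\ee^{-\lambda^2d_{j+1}u}\,\sA U(u)\sA_+X_j(t-u)\,\dd u .
\]
We sort the terms of the integral by $c=|S\cap S'|$. It suffices to show that the errors in the integral are $\lesssim\delta^{1/5}$ on average over $t$. First let $j\ge1$.

For $c=0$, Lemma \ref{kato} bounds the square of the integral by $\int_0^t\|R_SU_S(t-t')X_j(t')\|^2\dd t'$. The average of this over $t$ is at most $\fo_j^2$.

For $c=1$, Lemma \ref{disp} gives $\int\jb u^{-1}\fq_j\,\dd u\lesssim\delta^{9/10}$.

For $c=2$, it gives $\int\min\{\jb u^{-2},\jb u^2\fq_j\}\,\dd u\lesssim\delta^{9/40}$.

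For $c=3$, the integrand is $\lesssim\jb u^{-2}$. We may restrict to $u\le u_0=\delta^{-1/4}$ at the cost $\delta^{1/4}$, and the times $t<u_0$ are negligible. By \eqref{ansatz}, $\|\dot X_j-\ii\sE_0X_j\|\lesssim\delta$. So for $u\le u_0$ we may replace $X_j(t-u)$ by $\ee^{-\ii u\sE_0}X_j(t)$, and $\ee^{-\lambda^2d_{j+1}u}U(u)$ by $\ee^{\ii u\sE_0}$. The total error is $\lesssim\delta u_0^2$. After replacing sums by integrals and restoring $u>u_0$, we arrive at the diagonal part of \eqref{gold}.

For $j=0$ in case (I), only $c=3$ occurs. In case (II), only $c=2,3$ occur. Both integrands are $\lesssim\jb u^{-2}$, and the argument for $c=3$ leads to the full expression \eqref{gold}, cut at $u_0$.
\end{proof}

\subsection{The choice of the damping}

So far, no constant had to be sharp. We now use \eqref{sig} to show that late generations have small weight.

\begin{lemma}\label{flux}
The rates $d_j$ can be chosen such that
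\[
\sum_{j=1}^Jd_j\sup_t\|\sW(X_j(t))\|_\omega\to0\qquad\text{and}\qquad\fb_J=O(\delta^\infty).
\]
\end{lemma}

\begin{proof}
We use $\tau=\lambda^2t\le C$ as the time variable. Put
\[
m_j=\|Y_j\|_G^2,\qquad r_j=2\jb{Y_j,G\Re\Sigma\,Y_j}.
\]
By \eqref{sig}, $0\le r_j\le C_0jm_j$, with $C_0$ independent of $\delta$. Differentiating $m_j$ in $t$ produces the source term $2\Re\jb{-\ii\lambda\sA_+^*GY_j,X_{j-1}}$. By Lemma \ref{repl}, Lemma \ref{bounds} and the identity $\Re\Sigma^G=G\Re\Sigma$, we obtain
\begin{equation}\label{ode}
\partial_\tau m_j=-r_j-2d_jm_j+r_{j-1}+\mathrm{err}_j,\qquad\int|\mathrm{err}_j|\,\dd\tau\lesssim\delta^{1/5},\qquad m_j(0)=0 .
\end{equation}
Here $r_0=2\Re\jb{X_0,\Sigma^GX_0}$ is bounded, by \eqref{sig} and \eqref{pair}.

Take $d_j=0$ for $j\le\ell$. The function $z(\tau)=(1-\frac12\ee^{-C_0\tau})^{-1}$ lies in $(1,2]$ and satisfies $z'=-C_0z(z-1)$. Therefore
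\[
\partial_\tau\sum_{j\le\ell}z^jm_j\le\sum_{j\le\ell}jz^{j-1}m_j\big(z'+C_0z(z-1)\big)+C+2^\ell\sum_{j\le\ell}|\mathrm{err}_j|=C+2^\ell\sum_{j\le\ell}|\mathrm{err}_j| .
\]
Hence $\sup m_\ell\le\ee^{-\alpha\ell}$ for some $\alpha>0$ that does not depend on $\delta$. For $j\ge\ell$ put
\[
\theta_j=\max\big\{\exp\big(-\alpha\ell(5/4)^{j-\ell}\big),\,\delta^{1/6}\big\},\qquad d_{j+1}=\theta_j^{-1/3}.
\]
We claim that $\sup m_j\le\theta_j$. If this holds for $j-1$, then \eqref{ode} gives
\[
\sup m_j\le C_0j\theta_{j-1}^{4/3}+o(\delta^{1/6})\le\theta_j ,
\]
because $\theta_{j-1}^{5/4}\le\theta_j$ and $j\theta_{j-1}^{1/12}\le7\ell\ee^{-\alpha\ell/12}\to0$.

By Lemmas \ref{norm} and \ref{bounds}, $\|\sW(X_j)\|_\omega\le\theta_j^{1/2}+\delta^{1/3}$. The sum in the statement is thus at most $C\ell\ee^{-\alpha\ell/6}\to0$.

Finally, $(5/4)^5>\ee$, so $d_j=\delta^{-1/18}$ for $j>6\ell$. Lemma \ref{bounds} then gives $\fb_J\lesssim\delta^{\ell/36}$.
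\end{proof}

\subsection{Proof of Proposition \ref{kin}}

Let $X=X_0+X_>$. We differentiate $\alpha_{t-t'}\sW(X(t'))$ in $t'$ and use Lemma \ref{gen}. Since $\alpha_t$ is an isometry, the norm to be estimated is at most $\int_0^{T'}\|\sW(\dot X-\ii\sH X)\|_\omega\,\dd t$. By \eqref{ansatz},
\begin{align*}
\dot X-\ii\sH X={}&\big[\dot X_0-\ii(\sE+\lambda\sA_0+\sR)X_0+\lambda^2\Sigma X_0\big]-\sum_{j=0}^{J-1}\big[\lambda^2\Sigma X_j+\ii\lambda\sA_-Y_{j+1}\big]\\
&-(\lambda^2\Sigma+\ii\lambda\sA_++\ii\sA')X_J-\sum_{j=1}^J\big[\lambda^2d_jX_j+\ii\lambda(\sA_0+\sA_-)Z_j+\ii\sR X_j\big].
\end{align*}
The first bracket vanishes in case (I). In case (II) its norm is $\lesssim\delta^2$. By Lemma \ref{gen}(a),(d) and \eqref{pair}, its $G$-norm is
\[
\delta^2\big(\|\partial_\tau\phi_\tau-(2\ii Q\cdot k-\cL)\phi_\tau\|_\cH+o(1)\big).
\]
By Lemma \ref{norm}, it contributes $\mathcal R+o(1)$.

The first sum contributes $\lesssim\delta^{1/5}$, by Lemma \ref{repl}. The terms with $X_J$ and with $d_j$ contribute $o(1)$, by Lemma \ref{flux}. For the remaining terms, Lemma \ref{bounds} gives
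\begin{gather*}
\lambda\int\|(\sA_0+\sA_-)Z_j\|\,\dd t\lesssim\lambda T'^{1/2}\sup_\Gamma\|\Gamma Z_j\|_{L^2_t}\lesssim\delta^{9/10},\\
\int\|\sR X_j\|\,\dd t\lesssim T'\delta^{19/10}\fq_j\lesssim\delta^{4/5}.
\end{gather*}
This proves the proposition. \qed

\section{Step 5. Conclusion of Theorem \ref{main}}\label{sec:concl}

\subsection{Proof of (a) and (b)}

By Proposition \ref{eff}, it suffices to treat $H_{\rm eff}$ with the observables $A^K+A'$ and $B^K+B'$. We have
\[
\cC(A,B;t)=\jb{\rho^{1/2}A,\alpha_t(B)\rho^{1/2}}_{\rm HS},\qquad\text{so}\qquad|\cC(A,B;t)|\le\|A^*\|_\omega\|B\|_\omega .
\]
By \eqref{fluct} we may drop $A'$ and $B'$.

Put $\epsilon=0$ for $A=N_q(\zeta)^K$, and $\epsilon=\eps(k)$ for $A=a^*_{k,s}$. By Lemmas \ref{norm} and \ref{gen},
\[
\|[H,A]-\epsilon A\|_\omega\to0,\qquad\omega(AA^*)-\ee^{-\beta\epsilon}\omega(A^*A)\to0 .
\]
Jensen's inequality for the spectral measure of $[H,\cdot]$ gives
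\[
\Tr A^*\rho^{1/2}A\rho^{1/2}\ge\ee^{-\beta\epsilon/2}\omega(A^*A)-o(1).
\]
Expanding the square, we find $\|\rho^{1/2}A-\ee^{-\beta\epsilon/2}A\rho^{1/2}\|_2\to0$. So, uniformly in $t$,
\begin{equation}\label{std}
\cC(A,B;t)=\ee^{-\beta\epsilon/2}\,\omega(A^*\alpha_t(B))+o(1).
\end{equation}

For (b), apply Proposition \ref{kin} in case (I). By Lemma \ref{norm}, $\sW(X_>)$ is asymptotically orthogonal to $a^*_{k,s}$. Hence
\[
|\omega(a_{k,s}\alpha_t(a^*_{k,s}))|=(1-n(k))\,\ee^{-\lambda^2t\Re\sigma(k)}+o(1).
\]
The claim follows from \eqref{scat}, \eqref{sig} and \eqref{std}.

For (a), Lemma \ref{norm} and the density of $C_c^\infty$ in $\cH$ allow us to assume that $\phi,\zeta\in C_c^\infty$. Since $\cL$ is bounded, $C_c^\infty$ is a core for the generator $2\ii Q\cdot k-\cL$ of a contraction semigroup. We approximate the orbit of $\phi$ at finitely many times in the graph norm and interpolate linearly. This gives a trajectory of kind (II) with $\phi_0=\phi$ and $\mathcal R$ as small as we wish. It satisfies $\|\phi_\tau-\ee^{\tau(2\ii Q\cdot k-\cL)}\phi\|\le\mathcal R$. Proposition \ref{kin} and Lemma \ref{norm} now give
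\begin{equation}\label{final}
\omega\big(N_q(\zeta)^*\alpha_{\tau/\delta^2}N_q(\phi)\big)\to\jb{\zeta,\ee^{\tau(2\ii Q\cdot k-\cL)}\phi},
\end{equation}
uniformly on bounded intervals. With \eqref{std}, this proves (a).

\subsection{Collision invariants}

By symmetry, $\jb{\phi,\cL\phi}$ is one quarter of the integral of the squared modulus of the bracket in \eqref{defL} against $n_1(1-n_1)\,\dd\nu_{k_1}\dk_1$, summed over $s$. Hence $0\le\cL\le4\sup\nu$, and $\cL\phi=0$ exactly when the bracket vanishes almost everywhere.

This condition is invariant under translations in $k$, so we may mollify $\phi$. Rotating $k_1-k_2$ about the midpoint gives
\[
(k_1-k_2)\times\big(\nabla\phi(k_1,+)-\nabla\phi(k_2,-)\big)=0 .
\]
Letting $k_2\to k_1$, we see that the two gradients agree and that the Hessian is a multiple of the identity. So $\phi=\phi^0_s+\phi^1\cdot k+\phi^2|k|^2$, with constant coefficients.

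\subsection{Proof of (c)}

For $\phi\in\cH$ of polynomial growth and smooth, write $\tilde N(\phi)=N_q(\phi\,\chi(\cdot/2K))$. Decompose the interaction as $\mathcal V=\lambda V_*+V'=\int\mathcal V_x\,\dd x$, where $x$ is the position of the first leg. For $\phi\in\ker\cL$ define
\[
\cQ(\phi)=\tilde N(\phi)+\phi^2L^{-1}\int\ee^{\ii q\cdot x}\mathcal V_x\,\dd x .
\]
By \eqref{fluct}, $\|\cQ(\phi)-\tilde N(\phi)\|_\omega\lesssim\delta$.

We can write $[H,\cQ(\phi)]-[H_0,\tilde N(\phi)]=L^{-1}\int\ee^{\ii q\cdot x}F_x\,\dd x$. The kernel of $F_x$ is localized around $x$, with weighted $L^1$ norm $\lesssim\delta$. Conservation of particle number, spin, momentum and energy says that $\int F_x\,\dd x=0$. So we may replace $\ee^{\ii q\cdot x}$ by $\ee^{\ii q\cdot x}-\ee^{\ii q\cdot x_1}$, where $x_1$ is the first argument of the antisymmetrized kernel. This gains a factor $|q|$. By \eqref{fluct},
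\begin{equation}\label{cont}
\big\||q|^{-1}[H,\cQ(\phi)]-\tilde N(2\hat q\cdot k\,\phi)\big\|_\omega\to0 .
\end{equation}

Split $2\hat q\cdot k\,\phi=\cA\phi+\phi^\perp$, with $\Pi\phi^\perp=0$. Approximate $\phi^\perp$ in $\cH$ by $\zeta\in C_c^\infty$. By stationarity and \eqref{final} with $Q=0$, for each fixed $T_1$,
\[
\Big\|\frac{\delta^2}{T_1}\int_0^{T_1/\delta^2}\alpha_tN_q(\zeta)\,\dd t\Big\|_\omega^2\to\frac1{T_1^2}\int_0^{T_1}\!\!\int_0^{T_1}\jb{\zeta,\ee^{-|\tau-\tau'|\cL}\zeta}\,\dd\tau\,\dd\tau' .
\]
As $T_1\to\infty$, the right side tends to $\|\Pi\zeta\|^2$, which is as small as we wish.

Since $|q|^{-1}\gg\delta^{-2}$, we can cut $[0,\tau/|q|]$ into intervals of length $T_1/\delta^2$ and a negligible remainder. By stationarity, every interval obeys the same bound. Hence
\[
\Big\|\int_0^\tau\alpha_{\tau'/|q|}\tilde N(\phi^\perp)\,\dd\tau'\Big\|_\omega\to0
\]
uniformly in $\tau\le T$. Together with \eqref{cont}, this gives
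\[
\Big\|\alpha_{\tau/|q|}\cQ(\phi)-\cQ(\phi)-\ii\int_0^\tau\alpha_{\tau'/|q|}\cQ(\cA\phi)\,\dd\tau'\Big\|_\omega\to0 .
\]
Gr\"onwall's lemma on the five-dimensional space $\ker\cL$ now yields
\[
\big\|\alpha_{\tau/|q|}\cQ(\phi)-\cQ(\ee^{\ii\tau\cA}\phi)\big\|_\omega\to0 .
\]
The same holds for negative $\tau$, since $\alpha_t$ is an isometry.

For test functions, write $N_q(\phi)^K=\cQ(\Pi\phi)+\tilde N((1-\Pi)\phi)+o(1)$, and likewise for $\zeta$. The cross terms in $\omega(N_q(\zeta)^{K*}\alpha_{\tau/|q|}N_q(\phi)^K)$ tend to zero by Lemma \ref{norm}. The term with both orthogonal parts is bounded by the Cauchy--Schwarz inequality. Since $\tau/|q|\le TL\le L^2$, Proposition \ref{eff} and \eqref{std} apply, and the inequality in (c) follows.

Finally, put $k_\parallel=\hat q\cdot k$. Using $\beta n(1-n)=-\partial n/\partial\eps$ and integrating by parts, we find
\[
\cA1=2k_\parallel,\qquad\cA k_\parallel=|k|^2,\qquad\cA|k|^2=\frac{4\fe}\varrho\,k_\parallel,\qquad\|2k_\parallel\|^2=\frac{2\varrho}\beta .
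\]
Hence $\jb{1,\ee^{\ii\tau\cA}1}=\|1\|^2-\|\cA1\|^2c^{-2}(1-\cos c\tau)$, which is \eqref{sound}. \qed

\end{document}
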